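# Atomic bases exist exactly for tame cluster algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** A basis of a cluster algebra is atomic if its nonnegative combinations are exactly the elements with nonnegative Laurent expansion in every cluster. For every skew-symmetrizable exchange matrix and every coefficient semifield, we prove that some algebra between the cluster algebra and the upper cluster algebra has an atomic basis if and only if $|b_{ij}b_{ji}|\le 4$ in every seed. We also complete the classification of dense $g$-vector fans, proving the conjecture of Plamondon and Yurikusa on $X_6$ and $X_7$.

## 1. Introduction

Let $B=(b_{ij})$ be a skew-symmetrizable $r\times r$ integer matrix and $\mathbb P$ a semifield. Let $\mathcal A\subseteq\mathcal U$ be the cluster algebra and upper cluster algebra over $\mathbb{ZP}$ of a seed with matrix $B$ and arbitrary coefficients. For principal coefficients we write $\mathcal A_\bullet\subseteq\mathcal U_\bullet$.

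An element of $\mathcal U$ is *positive* if its Laurent coefficients in every cluster lie in $\mathbb{NP}$. An *atomic basis* of an algebra $R$ with $\mathcal A\subseteq R\subseteq\mathcal U$ is a $\mathbb{ZP}$-basis whose $\mathbb{NP}$-span is the set of positive elements of $R$. Fock and Goncharov [FG] conjectured that such bases always exist. Their existence is also the question motivating [C1].

**Previous results.** Atomic bases were constructed in finite and affine rank 2 [SZ], in type $A_2^{(1)}$ [C1], in finite type [C2, FT], and in type $\widetilde A$ [DT]. Mandel [Ma] proved that the theta basis of [GHKK] is atomic for a stronger notion of positivity, and observed that the two notions agree when the $g$-vector fan is dense. Mandel and Qin [MQ] proved atomicity of bracelets for surfaces, using an enlarged atlas for once-punctured closed surfaces.

In the other direction, Lee, Li and Zelevinsky [LLZ2] proved that a coefficient-free cluster algebra of rank 2 has no atomic basis when $|b_{12}b_{21}|>4$. We know of no earlier non-existence result for a connected matrix of rank at least 3.

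**New results.** Call $B$ *tame* if $|b'_{ij}b'_{ji}|\le4$ for every matrix $B'$ in its mutation class, and *wild* otherwise. For connected $B$ of rank at least 3, tame means mutation-finite. Let $\Delta\subseteq\mathbb R^r$ be the union of the $g$-vector cones.

**Theorem A.** *For any $B$, any $\mathbb P$ and any coefficients, the following are equivalent.*

1. *Some $\mathbb{ZP}$-algebra $R$ with $\mathcal A\subseteq R\subseteq\mathcal U$ has an atomic basis.*
2. *$B$ is tame.*
3. *The closure $\overline\Delta$ is convex for every choice of initial seed.*

Thus in wild type neither $\mathcal A$ nor $\mathcal U$ ever has an atomic basis. This is the main new implication. The converse rests on the following theorem.

**Theorem B.** *Let $B$ be connected and tame. Then $\overline\Delta=\mathbb R^r$, unless $B$ is of type $X_7$ or comes from a once-punctured closed surface or orbifold. In those cases $\overline\Delta$ is a half-space.*

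This was known in finite and affine type [RS], for surfaces and orbifolds [Y1, Y2], and for $E_{6,7,8}^{(1,1)}$ [PY]. The cases $X_6$ and $X_7$ were conjectured in [PY]. We prove these and the four remaining non-skew-symmetric types.

**Corollary C.**

1. *If $\mathcal A_\bullet=\mathcal U_\bullet$, then for any coefficients, $\mathcal A$ has an atomic basis if and only if $B$ is tame. In particular, a connected acyclic cluster algebra has an atomic basis if and only if it is of finite or affine type.*
2. *Suppose all theta functions are Laurent polynomials. Then $\mathcal U_\bullet$ has an atomic basis if and only if $\Delta$ is dense, or equivalently, $B$ is tame and has a reddening sequence.*

In tame cases not covered by the corollary, we construct $R$ but do not decide whether $\mathcal A$ or $\mathcal U$ itself has an atomic basis.

**Idea of the proof.** The identity $(1-y+y^2)(1+y)=1+y^3$ shows that crossing a wall of a scattering diagram can remove a negative coefficient. In wild type we find a polyhedral cone that is enclosed by walls and misses every cluster chamber. We then build a non-positive combination of theta functions whose negative Laurent coefficients are confined to that cone.

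## 2. Background on scattering diagrams

Fix a positive diagonal integer matrix $D$ with $DB$ skew-symmetric. Put
$$\langle m,n\rangle=m^TDn,\qquad n^\perp=\{Q:\langle Q,n\rangle=0\},\qquad |n|=\sum_i n_i,\qquad \hat y^n=y^nx^{Bn}.$$
Then $Bn\in n^\perp$. We work in $\Lambda=\mathbb Z[x^{\pm1}][[y]][y_1^{-1},\dots,y_r^{-1}]$. Square brackets extract coefficients, and inequalities in $\Lambda$ are coefficientwise.

A point of $\mathbb R^r$ is *generic* if it lies on no rational linear hyperplane, and *subgeneric* if it lies on exactly one. A ray from a generic point in a rational direction contains only generic and subgeneric points.

Facts (S1)–(S4) are results of [GHKK], written in the conventions of [FZ] and with the frozen directions divided out.

**(S1) Walls.** For each nonzero $n\in\mathbb N^r$ there is an $\mathbb N$-valued function $a_n$ on the subgeneric points of $n^\perp$. It is constant on the cones of a finite rational subdivision. We say that $P$ lies on a *wall with exponent $n$* if $a_n(P)>0$. We have $a_{e_i}=1$, and every other $a_n$ vanishes near $Bn$.

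Put $\phi_P=\prod_n(1+\hat y^n)^{a_n(P)}$. Crossing the hyperplane at $P$ acts on $\Lambda$ by
$$y\mapsto y,\qquad x^m\mapsto x^m\phi_P^{\,m\cdot\check n},$$
where $\check n$ is the primitive integer normal pointing to the side of departure. The composite along a path depends only on its endpoints; this is called *consistency*. For generic $Q$, let $f|_Q$ be the transport of $f\in\Lambda$ from the positive orthant to $Q$.

A given coefficient of $f|_Q$ is affected only by walls with $|n|$ below a fixed bound, and these lie in finitely many hyperplanes. Words such as "near" and "small" refer to this finite arrangement. If $m$ is transverse to the hyperplane through $P$ and $\epsilon>0$ is small, then
$$[x^my^\nu]\,f|_{P-\epsilon m}=[x^my^\nu]\big(f|_{P+\epsilon m}\cdot\phi_P^{\,p}\big),\qquad p=|m\cdot\check n|\ge1. \tag{1}$$
Indeed, all contributing monomials have the same pairing with $\check n$.

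**(S2) Theta functions.** For each $g\in\mathbb Z^r$ there is $\vartheta_g\in\Lambda$ such that every $\vartheta_g|_Q$ is $x^g$ times a series in $\mathbb N[[\hat y]]$ with constant term 1. Every $f\in\Lambda$ has a unique $y$-adically convergent expansion $f=\sum_g\alpha_g(f)\vartheta_g$ with coefficients involving only $y$. For every generic $Q$,
$$\alpha_g(f)=\lim_{s\to\infty}[x^g]\,f|_{Q+sg}. \tag{2}$$
This is the observation used in [GHKK, Proposition 6.4] and [Ma]. For large $s$, a broken line ending at $Q+sg$ with $x$-exponent $g$ cannot have bent on a wall of bounded order. Products of theta functions have nonnegative coefficients $\alpha_g$.

**(S3) Cluster cones.** The $g$-vectors $g_{i;t}$ of a seed $t$ form a sign-coherent basis of $\mathbb Z^r$ and span a cone $C_t$. The interior of $C_t$ meets no wall, and every subgeneric point of its boundary lies on a wall. For $g\in C_t\cap\mathbb Z^r$, the function $\vartheta_g$ is the corresponding cluster monomial, and $\vartheta_g|_Q=x^g$ for generic $Q\in C_t$. Thus for $f\in\mathcal U_\bullet$, the series $f|_Q$ is the Laurent expansion of $f$ in the seed $t$.

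Mutating the initial seed at $k$ transforms these cones by the homeomorphism
$$g_k\mapsto-g_k,\qquad g_j\mapsto g_j+[b_{jk}]_+[g_k]_+-[-b_{jk}]_+[-g_k]_+\quad(j\ne k), \tag{3}$$
where $[a]_+=\max(a,0)$; see also [NZ].

A *reddening sequence* exists exactly when the negative orthant is a cluster cone. The corresponding seed, labelled so that $g_{i;t}=-e_i$, again has matrix $B$. The open negative orthant meets no wall, so density of $\Delta$ implies that a reddening sequence exists.

**(S4) Polynomiality.** The set $\Theta=\{g:\vartheta_g\in\mathcal U_\bullet\}$ is a saturated submonoid of $\mathbb Z^r$ containing all $g$-vectors. For $g,g'\in\Theta$, the product $\vartheta_g\vartheta_{g'}$ is a finite sum of terms $y^\nu\vartheta_{g+g'+B\nu}$ with indices in $\Theta$. If $B$ has a reddening sequence, then $\Theta=\mathbb Z^r$ and the theta functions form a basis of $\mathcal U_\bullet$.

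**(S5) Freezing** (see [Mu]). Partition the indices as $J\sqcup F$. Let $B_J$ be the principal submatrix and $\pi:\mathbb R^r\to\mathbb R^J$ the projection. Setting $y_j=0$ for $j\in F$ leaves the walls with exponents in $\mathbb N^J$, and these form the pullback of the diagram of $B_J$.

We write $f|_Q^J$ for transport through these walls only, and $\theta_g=\vartheta_g|_{y_F=0}$ for their theta functions. They satisfy (1) and (S2), and $\theta_{g+e_j}=x_j\theta_g$ for $j\in F$.

A cone reached by mutations in $J$ contains each $e_j$, $j\in F$, and projects onto the corresponding cone of $B_J$. Every cluster cone of $B$ projects into a cluster cone of $B_J$. The latter follows by induction on the number of mutations, since the interior of a cluster cone crosses no pulled-back wall. Hence $\pi(\Delta)=\Delta(B_J)$. In particular, having a reddening sequence passes to principal submatrices. It is also invariant under mutation.

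**(S6) Coefficients.** Let $f\mapsto\bar f$ specialize $y$ to the initial coefficients in $\mathbb P$. By the separation formula [FZ], this sends cluster variables to $\mathbb P$-multiples of cluster variables. So it maps $\mathcal A_\bullet$ into $\mathcal A$ and $\mathcal U_\bullet$ into $\mathcal U$. For generic $Q\in C_t$, the Laurent coefficients of $\bar f$ in $t$ are the specializations of the $[x^m]f|_Q$, up to factors in $\mathbb P$.

## 3. The barrier lemma

**Lemma 3.1.** *Let $O\ne\mathbb R^r$ be an open convex rational polyhedral cone. Let $\mathcal N$ be a set such that every subgeneric point of $\partial O$ lies on a wall with exponent in $\mathcal N$. Let $f\in\Lambda$, and assume:*

(i) *$\alpha_g(f)\ge0$ for all $g\notin O$;*

(ii) *for each generic $Q\in O$ there is $\psi\ge0$ such that $f|_Q\ge(\hat y^n-1+\hat y^{-n})\psi$ for all $n\in\mathcal N$.*

*Then $f|_Q\ge0$ for every generic $Q\notin O$.*

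*Proof.* Suppose $[x^my^\nu]f|_Q<0$ for some generic $Q\notin O$. Choose such a triple $(Q,m,\nu)$ with $|\nu|$ minimal, and follow the ray $Q+sm$, $s\ge0$. Outside $O$, all coefficients of lower $y$-degree are nonnegative. By (1), the coefficient of $x^my^\nu$ therefore cannot increase while the ray remains outside $O$.

If the ray never enters $O$, then $m\notin O$, and (2) contradicts (i).

Otherwise it enters at a subgeneric point $P\in\partial O$. Write $\phi_P=(1+\hat y^n)\phi'$ with $n\in\mathcal N$ and $\phi'\ge0$. By (ii),
$$f|_{P+\epsilon m}\cdot\phi_P^{\,p}\ \ge\ \psi\,(\hat y^{-n}+\hat y^{2n})(1+\hat y^n)^{p-1}(\phi')^p\ \ge\ 0.$$
By (1), the coefficient of $x^my^\nu$ just before $P$ is nonnegative. This is a contradiction. ∎

## 4. The diagram around a face

Fix a partition $J\sqcup F$. Put $|n|_F=\sum_{j\in F}n_j$ and $e_F=\sum_{j\in F}e_j$. We find a polyhedral neighbourhood of $e_F$, enclosed by walls, in which only the walls of $B_J$ occur. This is closely related to the unfreezing criterion for theta functions in [CMMM]. We give a direct proof.

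For $j\in F$ let $W_j=y_j\theta_{Be_j}$. Each $W_j|^J_Q$ is $\hat y_j$ times a nonnegative series in the $\hat y_i$, $i\in J$. Let $S_Q$ be the set of $n$ such that $\hat y^n$ occurs in some nonempty product of the $W_j|_Q^J$, with repetitions allowed. By positivity, $S_Q$ is closed under addition.

**Lemma 4.1.** *Let $n\in\mathbb N^r$ with $|n|_F\ge1$, and let $Q\in n^\perp$ be subgeneric. If $a_n(Q)>0$, then $n\in S_Q$. If $|n|_F=1$, the converse also holds.*

*Proof.* We use induction on $|n|$, and move along the ray $Q+sBn\subset n^\perp$ from large $s$ down to $s=0$.

For large $s$, (S1) gives $a_n>0$ exactly when $n=e_j$ for some $j\in F$. If $|n|_F=1$, then (2) for the frozen diagram shows that this is also exactly when $n\in S_{Q+sBn}$. So both assertions hold for large $s$.

The relevant data change at only finitely many points $P=Q+sBn$, each lying on a further rational hyperplane. Fix such a $P$, and put $\Pi=\{n'\in\mathbb Q^r:\langle P,n'\rangle=0\}$. Since $Q$ is subgeneric, the form $\langle Bn,\cdot\rangle$ on $\Pi$ has kernel $\mathbb Qn$. So $\Pi$ is a plane on which the skew form $\langle B\,\cdot,\cdot\rangle$ is nondegenerate.

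The walls through $P$ have exponents $n'\in\Pi\cap\mathbb N^r$. The subspace $\Pi^\perp$ divides each $n'^\perp$ into an *incoming* half, containing $P+\epsilon Bn'$, and an *outgoing* half. We must pass from the incoming half of $n^\perp$ to the outgoing half.

If $\Pi$ contains a nonzero vector of $\mathbb N^J$, call it $u$; it spans the kernel of $|\cdot|_F$ on $\Pi$. Otherwise let $u$ span the kernel of $|\cdot|$ on $\Pi$, so that $u^\perp$ carries no wall. On $\Pi$, the form $n'\mapsto\langle Bn',u\rangle$ is proportional to $|n'|_F$ in the first case and to $|n'|$ in the second. So all incoming halves with $|n'|_F>0$ lie on one side of $u^\perp$, and all the outgoing ones lie on the other.

Write $S_{\rm in},S_{\rm out}$ for the sets $S$ on these two sides. Let $U$ be the crossing of $u^\perp$ from the first side to the second. It is the same on both halves of $u^\perp$, by consistency of the frozen diagram. Let $G_{\rm in},G_{\rm out}$ be the ordered products of the crossings of the incoming and outgoing halves with $|n'|_F>0$, each crossed from its positive side. Consistency around $P$ gives
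$$G_{\rm out}=U\,G_{\rm in}\,U^{-1}. \tag{4}$$

Define derivations by $\xi_{v}(x^m)=\langle m,v\rangle\hat y^vx^m$ and $\xi_v(y)=0$. They satisfy
$$[\xi_v,\xi_w]=\langle Bw,v\rangle\,\xi_{v+w}.$$
So under the identification $\xi_w\leftrightarrow\hat y^w$, conjugation by $U$ becomes the action of $U$ on functions. The logarithm of the crossing with function $1+\hat y^v$ is $\kappa_v\xi_v$, with $\kappa_v>0$, plus multiples of $\xi_{2v},\xi_{3v},\dots$.

From now on, ignore exponents that are not componentwise at most $n$. By induction, and by the assertion for $n$ on the incoming side, all incoming exponents lie in $S_{\rm in}$. So $\log G_{\rm in}$ is supported in $S_{\rm in}\cap\Pi$.

For $n'$ in this set, $U$ multiplies $\hat y^{n'}$ by a positive power of the wall function on $u^\perp$, because $Bn'$ points to the side of departure. The same power applies to every $\hat y^{n'+ku}$. Apply $U$ to a product of the $W_j$ containing $\hat y^{n'}$. There is no cancellation among these terms, so $U\hat y^{n'}$ is supported in $S_{\rm out}$.

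By (4), $\log G_{\rm out}$ is supported in $S_{\rm out}$. Suppose $n\notin S_{\rm out}$. All smaller outgoing exponents lie in $S_{\rm out}$ by induction, so they cannot contribute to the coefficient of $\xi_n$. That coefficient is therefore $\kappa_na_n^{\rm out}$, and $a_n^{\rm out}=0$.

Finally, suppose $|n|_F=1$ and $n\in S_{\rm out}$. Then $\hat y^n$ occurs in $U\hat y^{n'}$ for some $n'\in S_{\rm in}\cap\Pi$ with $n'\le n$ and $|n'|_F=1$. We already know that $a_{n'}^{\rm in}>0$. The part of (4) that is linear in $y_F$ reads
$$\sum_{|v|_F=1}\kappa_va_v^{\rm out}\,\hat y^v=\sum_{|v|_F=1}\kappa_va_v^{\rm in}\,U\hat y^v .$$
All terms on the right are nonnegative, so $a_n^{\rm out}>0$. ∎

**Proposition 4.2.** *Suppose $B_J$ has a reddening sequence. There is a finite set $\mathcal P\subset\{n\in\mathbb N^r:|n|_F=1\}$ such that the cone*
$$\Xi=\{Q:\langle Q,n\rangle>0\text{ for all }n\in\mathcal P\}$$
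*has the following properties.*

(a) *Every wall meeting $\Xi$ has exponent in $\mathbb N^J$.*

(b) *Every subgeneric point of $\partial\Xi$ lies on a wall with exponent in $\mathcal P$.*

*In particular, $f|_Q=f|_Q^J$ for generic $Q\in\Xi$.*

*Proof.* Let $Q_-$ be a generic point of the negative orthant. Let $\mathcal P$ consist of the exponents occurring in the series $W_j|^J_{Q_-}$. It is finite by (S3) and (S4) for $B_J$.

Let $Q$ be a point with $\pi(Q)$ generic. Travel from the negative orthant to $Q$ along $Q-s(1,\dots,1)$. Every wall crossed with exponent $u\in\mathbb N^J$ satisfies $\langle Q,u\rangle>0$. Give $\hat y^n$ the weight $\langle Q,n\rangle$. Each such crossing only adds terms of higher weight, so $W_j|_Q^J$ and $W_j|^J_{Q_-}$ have the same part of lowest weight.

If $Q\in\Xi$, every element of $S_Q$ therefore has positive weight. The exponent of a wall through $Q$ has weight zero, so Lemma 4.1 gives (a).

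If $Q\in\partial\Xi$ is subgeneric, the lowest weight is zero for some $j$, and it is attained by some $n\in\mathcal P$. Then $n\in S_Q$, and Lemma 4.1 gives (b).

The last statement holds because $\Xi$ is convex and contains the open positive orthant. ∎

Note also that $e_F\in\Xi$, and that $\overline\Xi+ae_F\subseteq\Xi$ for every $a>0$.

## 5. Wild type

We prove (1)⇒(2) in Theorem A. Let $B$ be wild. Choose the initial seed and its labelling so that $b=|b_{12}|\ge b'=|b_{21}|$ and $bb'>4$. Put $J=\{1,2\}$.

**Theorem 5.1.** *There are $c\in\mathbb Z^r$, a finite set $E\subset\mathbb Z^r\setminus\{c\}$, and $\beta_s\in\mathbb N[y^{\pm1}]$ such that:*

(i) *$\vartheta_s=\theta_s\in\mathcal A_\bullet$ for all $s\in E\cup\{c\}$;*

(ii) *the element $f=\sum_{s\in E}\beta_s\vartheta_s-\vartheta_c$ is positive in every cluster.*

*Proof.* We may assume $B$ is connected, since mutations in other components do not affect the elements constructed.

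*Step 1: an enclosed cone.* The rank 2 fan $\Delta(B_J)$ is disjoint from the convex cone
$$\{-B_Jn:\ n\in\mathbb R^2_{>0},\ q(n)<0\},\qquad q(n)=b'n_1^2-bb'n_1n_2+bn_2^2;$$
see [GHKK, Example 1.15]. For $1\le k\le b$, the ray through $-B_J(k,1)$ is a wall with exponent $(k,1)$. To see this, apply Lemma 4.1 to $B_J$ with the index 2 frozen: on that ray, $W_2$ equals $\hat y_2(1+\hat y_1)^b$.

Now $q(k,1)=b-b'k(b-k)$. If $b'\ge2$, then $b\ge3$ and this is negative for $k=1,2$. If $b'=1$, then $b\ge5$ and it is negative for $k=2,3$. Let $\Sigma\subset\mathbb R^2$ be the open sector between the two corresponding rays.

Every rank 2 matrix has a reddening sequence, so Proposition 4.2 applies. Put
$$O=\Xi\cap\pi^{-1}(\Sigma).$$
By (S5), $O$ misses every cluster cone. By Proposition 4.2(b), there is a finite set $\mathcal N$ of exponents of walls such that every subgeneric point of $\partial O$ lies on a wall with exponent in $\mathcal N$.

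Moreover $Bn\ne0$ for $n\in\mathcal N$. Otherwise (S1) would force $n=e_i$, and then $B$ would have a zero column. Define
$$h=\sum_{n\in\mathcal N}\big(y^n\theta_{Bn}+y^{-n}\theta_{-Bn}\big).$$
For any $c$, (S2) and (S4) in rank 2 give a finite expansion $h\theta_c=\sum_s\beta_s\theta_s$ with $\beta_s\in\mathbb N[y^{\pm1}]$.

*Step 2: choosing $c$ so that $\beta_c=0$.* A term of $(h\theta_c)|_Q^J$ has the form $\hat y^{\pm n+\nu'}\cdot x^c\hat y^\nu$, with $n\in\mathcal N$ and $\nu,\nu'\in\mathbb N^J$. It has $x$-exponent $c$ only if $B(\nu+\nu')=\mp Bn$. As $B_J$ is invertible, this forces $|\nu|\le k$ for a constant $k$ independent of $c$.

Consider the hyperplanes $u^\perp$ with $u\in\mathbb N^J$ and $0<|u|\le k$. Choose $c$ with $\pi(c)\in\Sigma$ such that all the points $c+B\nu$, for $\nu\in\mathbb N^J$ with $|\nu|\le k$, lie in one open chamber of this arrangement. A large multiple of any lattice point of $\pi^{-1}(\Sigma)$ off the arrangement will do.

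For generic $Q$ in that chamber, the rays from $Q$ in the directions $c+B\nu$ stay in the chamber. By (2), $\theta_c|_Q^J$ has no term $x^c\hat y^\nu$ with $0<|\nu|\le k$. Therefore
$$[x^c](h\theta_c)|_Q^J=[x^0]\,h|_Q^J=0.$$
The last equality is (2) with $g=0$, using $Bn\ne0$. One more application of (2) gives $\beta_c=0$. Let $E=\{s:\beta_s\ne0\}$.

*Step 3: shifting.* Multiplying the expansion by $x^{Ne_F}$ adds $Ne_F$ to $c$ and to every element of $E$. For large $N$ we get $c\in O$. We claim that (i) then holds as well.

Let $x_1',x_2'$ be the variables obtained by one mutation. By [BFZ] in rank 2, each $\theta_s$ is a polynomial in $x_1,x_2,x_1',x_2'$ over $\mathbb Z[y^{\pm1},x_F^{\pm1}]$. So it lies in $\mathcal A_\bullet$ after a large shift.

The projected $g$-vectors of $x_1,x_2,x_1',x_2'$ generate $\mathbb Z^2$ as a monoid. So after a large shift, $x^s$ is the $y$-constant term of a monomial $M$ in $x_1,\dots,x_r,x_1',x_2'$. By (S2), $0\le\vartheta_s\le M$. Since $M$ does not involve $y_F$, neither does $\vartheta_s$. Hence $\vartheta_s=\theta_s$.

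*Step 4: positivity.* We have $f=(h-1)\theta_c$. Its only negative theta coefficient is at $c\in O$. For generic $Q\in O\subseteq\Xi$ and $n\in\mathcal N$, Proposition 4.2 gives
$$f|_Q=\big(h|_Q^J-1\big)\,\theta_c|_Q^J\ \ge\ (\hat y^n-1+\hat y^{-n})\,\theta_c|_Q^J .$$
By Lemma 3.1, $f$ is nonnegative outside $O$, and hence in every cluster. ∎

**Proof of (1)⇒(2).** Suppose $R$ has an atomic basis. Its positive elements then form a free commutative monoid under addition, generated by the $\mathbb P$-multiples of the basis elements.

Send $\mathbb P$ and the variables $x_j$, $j\in F$, to 1. This maps nonzero positive elements of $\mathcal U$ to nonzero positive elements of the coefficient-free cluster algebra of $B_J$. For $s\in E\cup\{c\}$, it maps $\bar\theta_s$ to a rank 2 theta function. Rank 2 theta functions are greedy elements [CG+], and a greedy element is not a sum of two nonzero positive elements [LLZ1]. So each $\bar\theta_s$ is one of the free generators.

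Theorem 5.1 gives the following relation in this monoid:
$$\bar f+\bar\theta_c=\sum_{s\in E}\bar\beta_s\bar\theta_s.$$
It forces $\bar\theta_c\in\mathbb P\bar\theta_s$ for some $s\in E$. Comparing $x$-exponents gives $c\in s+B\mathbb N^J$ and $s\in c+B\mathbb N^J$. Since $B_J$ is invertible, $s=c$, a contradiction. ∎

## 6. The $g$-vector fan in tame type

Call $B$ *dense* if $\overline\Delta=\mathbb R^r$. By (3), this is invariant under mutation. Let $L=L(B)$ be the set of limits of sequences
$$\sum_i\lambda_{ik}\,g_{i;t_k},\qquad \lambda_{ik}\ge0,\quad\lambda_{ik}\to0\ \text{ as }k\to\infty .$$

**Lemma 6.1.** *Suppose every proper principal submatrix of every matrix in the mutation class of $B$ is dense. Then the $g$-vector of every cluster variable is an interior point of $\overline\Delta$, and $\partial\overline\Delta\subseteq L$.*

*Proof.* Given a cluster variable, change the initial seed so that its $g$-vector is $e_j$. Apply Proposition 4.2 with $F=\{j\}$. The interior of a cluster cone containing $e_j$ meets $\Xi$, and by (b) it cannot cross $\partial\Xi$. So every such cone lies in $\overline\Xi$.

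Let $C$ be a cluster cone of $B_J$, and $\widetilde C$ the corresponding cone of $B$. The set $\Xi\cap\pi^{-1}(\operatorname{int}C)$ is convex, meets no wall, and contains $\operatorname{int}\widetilde C$. So it equals $\operatorname{int}\widetilde C$. Since $B_J$ is dense, $\Xi\subseteq\overline\Delta$. This proves the first assertion.

Now let $Q\in\overline\Delta\setminus L$. Write $Q=\lim Q_k$ with $Q_k=\sum_i\lambda_{ik}g_{i;t_k}$ and $\lambda_{ik}\ge0$. Along a subsequence, some $\lambda_{ik}$ is at least a constant $a>0$. Sign-coherence gives $\|Q_k\|_1=\sum_i\lambda_{ik}\|g_{i;t_k}\|_1$, so the corresponding $g$-vectors are bounded. We may take them to be constant and, after changing the initial seed, equal to $e_j$. Then $Q_k-ae_j\in\overline\Xi$, so
$$Q\in\overline\Xi+ae_j\subseteq\Xi\subseteq\operatorname{int}\overline\Delta .\qquad∎$$

### Proof of Theorem B

We use induction on the rank. By the classification [FST] and the known cases [RS, Y1, Y2], it suffices to treat:

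- $X_6$ and $X_7$;
- the elliptic types $E_6^{(1,1)},E_7^{(1,1)},E_8^{(1,1)}$;
- the folded types $G_2^{(*,+)},G_2^{(*,*)},F_4^{(*,+)},F_4^{(*,*)}$, which have rank 4 or 6.

All of these except $X_7$ have reddening sequences, by [Mi] and [GK, Theorem 4.14]. So do all principal submatrices throughout their mutation classes. A half-space cannot contain both the positive and the negative orthant, so the proper submatrices are dense by induction. Thus Lemma 6.1 applies to them.

**Type $X_7$.** This quiver consists of three triangles $0\to v_i\rightrightarrows w_i\to0$. Its mutation class contains only one other quiver [DO], obtained by mutating at 0. That quiver has arrows $v_i\to0\to w_i$, $v_i\to w_i$, and $w_i\to v_j$ for $j\ne i$.

By induction, the only connected tame quiver of rank at most 6 that is not dense is the Markov quiver. Neither of the two quivers contains it, so Lemma 6.1 applies here too.

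The kernel of $B$ is spanned by $\delta=(2,1,1,1,1,1,1)$, with the entry 2 at the vertex 0. For the other quiver the kernel is spanned by $(1,\dots,1)$. Grade the coefficient-free algebra by $\delta$. In every seed, the degrees of the cluster variables form a primitive kernel vector. It is positive by induction, since adjacent seeds share variables. Hence
$$\delta\cdot m\in\{1,2\}\quad\text{for every exponent }m\text{ of every cluster variable.} \tag{5}$$
So $\Delta\subseteq\{\delta\cdot g\ge0\}$ and $L\subseteq\{\delta\cdot g=0\}$. Lemma 6.1 gives $\overline\Delta=\{\delta\cdot g\ge0\}$.

**Type $X_6$.** This is $X_7$ with $w_3$ deleted. Let $\ell$ be the restriction of $\delta$. Each cluster variable of $X_6$ is obtained by setting $x_{w_3}=1$ in a cluster variable of $X_7$ that is a polynomial in $x_{w_3}$. By (5), each of its exponents $m$ satisfies $\ell\cdot m\le2$. This holds in every seed with this quiver.

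Let $g$ be the $g$-vector of a cluster variable. The monomial $x^g$ occurs in every $\vartheta_g|_Q$. In the initial seed it has exponent $g$. The seed of the negative orthant has the same quiver, and there it has exponent $-g$. Thus $|\ell\cdot g|\le2$, and $L\subseteq\{\ell\cdot g=0\}$. Both open half-spaces meet $\Delta$, so Lemma 6.1 gives $\overline\Delta=\mathbb R^6$.

**Elliptic types.** We show that $L$ lies in a finite union of planes.

These algebras are categorified by the cluster category $\mathcal C$ of a tubular weighted projective line [BG]. Cluster variables correspond to exceptional sheaves, and clusters to tilting sheaves. Let $T=\bigoplus T_i$ be the initial tilting sheaf. Then $g(X)=[T^0]-[T^1]$, where $T^1\to T^0\to X\to T^1[1]$ is the minimal triangle with $T^0,T^1\in\operatorname{add}T$. The objects $T^0$ and $T^1$ have no common summand [DK].

We use the following standard facts [LM], where $\chi$ is the Euler form.

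- There are finitely many exceptional sheaves of each slope.
- For indecomposable sheaves $Y,X$ of different slopes, one of $\operatorname{Hom}(Y,X)$ and $\operatorname{Ext}^1(Y,X)$ vanishes.
- The form $\chi$ is nondegenerate, and $\chi(v,v)$ is positive semidefinite with a two-dimensional radical $H$.
- On $H$, the form $\chi$ is skew and nondegenerate, and the rank function is not identically zero.

We first claim that there is a continuous piecewise linear map $G$, with finitely many linear pieces, such that $g(X)=G([X])$ for all but finitely many exceptional $X$.

Let $T_i\to U_i\to T_i^*\to T_i[1]$ be an exchange triangle. The multiplicity of $T_i$ in $T^0$ is the dimension of the cokernel of
$$\operatorname{Hom}_{\mathcal C}(U_i,X)\to\operatorname{Hom}_{\mathcal C}(T_i,X).$$
The triangle lifts to the derived category, because $\operatorname{Ext}^1_{\mathcal C}(T_i^*,T_i)$ is one-dimensional. There the associated long exact sequences are bounded. So the dimension of this cokernel is a fixed alternating sum of numbers $\dim\operatorname{Hom}(Y,X)$ and $\dim\operatorname{Ext}^1(Y,X)$, with $Y$ in a fixed finite set of indecomposable sheaves. Away from finitely many slopes, these numbers equal $[\pm\chi(Y,X)]_+$. The dual argument, applied to the approximation $X\to T^1[1]$, treats $T^1$. This proves the claim.

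For a fixed sheaf $Y$, the triangle defining $g(X)$ bounds $|\chi(Y,X)|$ by a constant times $\|g(X)\|_1$. Hence $[X]=O(\|g(X)\|_1)$.

Consider a point $\lim\sum_i\lambda_{ik}g(X_{ik})$ of $L$. By sign-coherence and the last bound, we may assume that $\lambda_{ik}[X_{ik}]\to h_i$. The point then equals $\sum_iG(h_i)$.

Since $\chi(X_{ik},X_{ik})=1$ and $\lambda_{ik}\to0$, we have $h_i\in H$. Since the $X_{ik}$ form a tilting sheaf, $\chi(h_i,h_j)\ge0$ for all $i,j$. As $\chi$ is skew and nondegenerate on $H$, the $h_i$ lie on one line.

The $h_i$ have nonnegative rank. So either they lie on one ray, and the point lies in $G(H)$, or they lie on the line $\mathbb Rh_\infty\subset H$ of rank zero, and the point lies in the span of $G(h_\infty)$ and $G(-h_\infty)$. Thus $L$ lies in a finite union of planes.

In dimension at least 4, the complement of such a union is connected and dense. So Lemma 6.1 gives density.

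**Folded types.** Matrices with the same diagram are conjugate by a positive diagonal matrix, which also conjugates the maps (3). So we may choose any matrix $B$ with the given diagram.

By [FST], we can choose one with an unfolding $\widetilde B$ of elliptic type. This means that the indices of $\widetilde B$ are partitioned into sets $I_1,\dots,I_r$, that the $(I_i,I_j)$ block has entries of one sign and row sums $b_{ij}$, and that this persists when mutation at $k$ is matched with mutation at all of $I_k$. (The column-sum convention of [FST] replaces $B$ by $-B^T$, which has the same diagram.)

The linear embedding $\iota(e_i)=\sum_{a\in I_i}e_a$ intertwines the maps (3). So it sends each $g$-vector of a seed to a sum of $g$-vectors of the corresponding seed of $\widetilde B$. Hence $\iota(L(B))\subseteq L(\widetilde B)$, and $L(B)$ lies in a finite union of planes. Since $r\ge4$, Lemma 6.1 again gives density. ∎

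We need one more fact about the half-space cases.

**Lemma 6.2.** *If $B$ is connected and tame with $\overline\Delta=\{\delta\cdot g\ge0\}$, $\delta\neq0$, then $\delta\cdot g>0$ for the $g$-vector of every cluster variable, and $\delta^TB=0$.*

*Proof.* For $X_7$ this was shown above. For a closed surface or orbifold, deleting an index amounts to cutting along an arc, which creates boundary on every component. So all proper submatrices are dense, and Lemma 6.1 gives the first statement. In particular, every $\delta_i$ is positive.

By Theorem B, the map (3) takes the hyperplane $\delta\cdot g=0$ to a hyperplane. Its two linear pieces differ by the shear $g\mapsto g+g_kBe_k$, which must therefore preserve $\delta\cdot g=0$. So $\delta\cdot Be_k=0$. ∎

## 7. Atomic bases in tame type

Let $B$ be connected and tame. Put
$$K=\operatorname{int}\overline\Delta,\qquad\Gamma=(K\cap\mathbb Z^r)\cup\{0\}.$$
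By Theorem B, $K$ is convex, and it lies in the convex hull of $\Delta$. So $\Gamma\subseteq\Theta$ by (S4).

Let $R$ be the $\mathbb{ZP}$-span of $\{\bar\vartheta_g:g\in\Gamma\}$. By (S4) and Lemma 6.2, $R$ is an algebra with $\mathcal A\subseteq R\subseteq\mathcal U$.

Mandel's argument [Ma] recovers theta coefficients to any finite order in $y$. To specialize $y$ we need an exact version; compare [MQ].

**Lemma 7.1.** *Let $g\in\Gamma$, and let $E\subset\Gamma$ be finite. There is a generic $Q\in\Delta$ such that, for all $g'\in E$, the coefficient $[x^g]\vartheta_{g'}|_Q$ is $1$ if $g'=g$ and $0$ otherwise.*

*Proof.* For $g=0$ this is (2). Let $g\ne0$.

For $q\in\Gamma$, let $d(q)$ be the total $y$-degree of $\vartheta_q$. By positivity, if $y^\nu\vartheta_s$ occurs in $\vartheta_q\vartheta_{q'}$, then
$$|\nu|+d(s)\le d(q)+d(q'). \tag{6}$$
In particular $d$ is subadditive. So $\bar d(q)=\lim_k d(kq)/k$ extends to a convex, positively homogeneous function on $K$. It agrees with $d$ at lattice points of cluster cones. Being convex and homogeneous, it is Lipschitz with some constant $C$ on an open convex cone $V\subseteq K$ containing $g$.

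Let $Q\in V\cap C_t$ be generic. Choose a lattice point $q$ with both $q$ and $q+g$ in $V\cap\operatorname{int}C_t$. By (2) and (S3),
$$\alpha_{q+g}(\vartheta_q\vartheta_{g'})=[x^g]\,\vartheta_{g'}|_Q .$$
By (6), this coefficient has $y$-degree at most $k=\max_{g'\in E}d(g')+C\|g\|$. This bound is independent of $t$.

Shrink $V$ so that every hyperplane $n^\perp$ with $n\in\mathbb N^r$ and $0<|n|\le k$ that meets $V$ contains $g$. Since $g\in\overline\Delta$, there is still a generic $Q\in V\cap\Delta$. The ray $Q+sg$ crosses none of these hyperplanes, so (2) gives the claim. ∎

**Proof of (2)⇒(1) in Theorem A.** Let $f=\sum_{g\in E}\gamma_g\bar\vartheta_g$ with $\gamma_g\in\mathbb{ZP}$. By Lemma 7.1 and (S6), each $\gamma_g$ is, up to a factor in $\mathbb P$, a Laurent coefficient of $f$ in some cluster. So $f=0$ implies that all $\gamma_g$ vanish, and positivity of $f$ implies that all $\gamma_g$ lie in $\mathbb{NP}$. The $\bar\vartheta_g$ are themselves positive, so they form an atomic basis of $R$.

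For disconnected $B$, take products of the basis elements of the components and apply Lemma 7.1 in each component. ∎

**Proof of (2)⇔(3).** If $B$ is tame, Theorem B shows that $\overline\Delta$ is a product of vector spaces and half-spaces, so it is convex.

If $B$ is wild, take the seed of Section 5. Then $\pi(\Delta)=\Delta(B_J)$ contains the positive and negative quadrants but misses an open sector. So $\overline\Delta$ is not convex. ∎

**Proof of Corollary C.** If $B$ is tame and $\mathcal A_\bullet=\mathcal U_\bullet$, then every $\bar\vartheta_g$ with $g\in\Gamma$ lies in $\mathcal A$, so $R=\mathcal A$. With Theorem A this proves the first statement of part 1. Acyclic matrices satisfy the hypothesis [BFZ], and the connected tame acyclic matrices are those of finite or affine type.

For part 2, Theorems A and B show that $\Delta$ is dense exactly when $B$ is tame and has a reddening sequence. In that case $R=\mathcal U_\bullet$ by (S4). Wild matrices are excluded by Theorem A. It remains to show that if $\Theta=\mathbb Z^r$ and there is no reddening sequence, then $\mathcal U_\bullet$ has no atomic basis.

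Let $O$ be the open negative orthant, which then misses all cluster cones. Fix a lattice point $c\in O$. Lemma 3.1 with $\mathcal N=\{e_1,\dots,e_r\}$ shows that
$$\sum_{i}\sum_{\pm}y_i^{\pm1}\vartheta_{\pm Be_i}\vartheta_c\ -\ \vartheta_c$$
is positive.

Suppose the positive elements form a free monoid, and write $\vartheta_c$ as a sum of free generators. One of them, say $z$, contains the monomial $x^c$. Then $z\equiv x^c$ modulo $y$, so $x^c$ occurs in $z|_Q$ for every $Q$. By freeness, $y_i^{\pm1}\vartheta_{\pm Be_i}\vartheta_c-z$ is positive for some $i$ and some sign.

The plus sign is impossible, since that product is divisible by $y_i$. For the minus sign, take $Q$ in the cone of the seed obtained by one mutation at $i$, so that $Q_i<0$. The monomial $x^c$ can occur in the product only if $\vartheta_c|_Q$ contains $x^c\hat y_i$, or $\vartheta_{-Be_i}|_Q$ contains $x^{-Be_i}\hat y_i$. These two coefficients change only across $e_i^\perp$. Since $c_i<0$ and $(Be_i)_i=0$, both vanish by (2). This is a contradiction. ∎

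## References

- [BG] M. Barot, C. Geiss, *Tubular cluster algebras*, Math. Z. 271 (2012).
- [BFZ] A. Berenstein, S. Fomin, A. Zelevinsky, *Cluster algebras III*, Duke Math. J. 126 (2005).
- [C1] G. Cerulli Irelli, *Cluster algebras of type $A_2^{(1)}$*, arXiv:0904.2543.
- [C2] G. Cerulli Irelli, *Positivity in skew-symmetric cluster algebras of finite type*, preprint (2011).
- [CG+] M.-W. Cheung, M. Gross, G. Muller, G. Musiker, D. Rupel, S. Stella, H. Williams, *The greedy basis equals the theta basis*, J. Combin. Theory Ser. A 145 (2017).
- [CMMM] M.-W. Cheung, T. Magee, T. Mandel, G. Muller, *Valuative independence and cluster theta reciprocity*, arXiv:2505.09585.
- [DK] R. Dehy, B. Keller, *On the combinatorics of rigid objects in 2-Calabi–Yau categories*, IMRN (2008).
- [DO] H. Derksen, T. Owen, *New graphs of finite mutation type*, arXiv:0804.0787.
- [DT] G. Dupont, H. Thomas, *Atomic bases in cluster algebras of types $A$ and $\widetilde A$*, arXiv:1106.3758.
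- [FST] A. Felikson, M. Shapiro, P. Tumarkin, *Skew-symmetric cluster algebras of finite mutation type*, arXiv:0811.1703; *Cluster algebras of finite mutation type via unfoldings*, arXiv:1006.4276; *Cluster algebras and triangulated orbifolds*, Adv. Math. 231 (2012).
- [FT] A. Felikson, P. Tumarkin, *Bases for cluster algebras from orbifolds*, arXiv:1511.08023.
- [FG] V. Fock, A. Goncharov, *Cluster ensembles, quantization and the dilogarithm*, Ann. Sci. ÉNS 42 (2009).
- [FZ] S. Fomin, A. Zelevinsky, *Cluster algebras IV*, Compos. Math. 143 (2007).
- [GK] Z. Greenberg, D. Kaufman, *Cluster modular groups of affine and doubly extended cluster algebras*, arXiv:2107.10334.
- [GHKK] M. Gross, P. Hacking, S. Keel, M. Kontsevich, *Canonical bases for cluster algebras*, J. Amer. Math. Soc. 31 (2018).
- [LLZ1] K. Lee, L. Li, A. Zelevinsky, *Greedy elements in rank 2 cluster algebras*, arXiv:1208.2391.
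- [LLZ2] K. Lee, L. Li, A. Zelevinsky, *Positivity and tameness in rank 2 cluster algebras*, arXiv:1303.5806.
- [LM] H. Lenzing, H. Meltzer, *Sheaves on a weighted projective line of genus one, and representations of a tubular algebra*, CMS Conf. Proc. 14 (1993).
- [Ma] T. Mandel, *Theta bases are atomic*, arXiv:1605.03202.
- [MQ] T. Mandel, F. Qin, *Bracelets bases are theta bases*, arXiv:2301.11101.
- [Mi] M. Mills, *Maximal green sequences for quivers of finite mutation type*, Adv. Math. 319 (2017).
- [Mu] G. Muller, *The existence of a maximal green sequence is not invariant under quiver mutation*, Electron. J. Combin. 23 (2016).
- [NZ] T. Nakanishi, A. Zelevinsky, *On tropical dualities in cluster algebras*, Contemp. Math. 565 (2012).
- [PY] P.-G. Plamondon, T. Yurikusa, with an appendix by B. Keller, *Tame algebras have dense $g$-vector fans*, arXiv:2007.04215.
- [RS] N. Reading, D. Speyer, *Cambrian frameworks for cluster algebras of affine type*, Trans. Amer. Math. Soc. 370 (2018).
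- [SZ] P. Sherman, A. Zelevinsky, *Positivity and canonical bases in rank 2 cluster algebras of finite and affine types*, Mosc. Math. J. 4 (2004).
- [Y1] T. Yurikusa, *Density of $g$-vector cones from triangulated surfaces*, IMRN (2020).
- [Y2] T. Yurikusa, *Denseness of $g$-vector cones from weighted orbifolds*, preprint (2023).
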